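\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\tp}{\mathit{top}}
\newcommand{\rep}{\mathit{rep}}

\title{Approximate Sparsest Cuts in Planar Graphs in $O(n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
For every fixed $\eps>0$ we give a deterministic $O(n)$ time algorithm that finds a $(1+\eps)$-approximate sparsest cut or minimum quotient cut in a planar graph with polynomially bounded integer costs and weights. The dependence on $1/\eps$ is polynomial.
The best guarantee previously known in near-linear time was the constant factor of Abboud {\it et al.} from STOC'20.
We run a divide-and-conquer algorithm on the boundary vertices of an $r$-division, with dense distance graphs replaced by labels that also keep track of enclosed weight.
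\end{abstract}

\section{Introduction}
This paper is about the sparsest cut and minimum quotient cut problems in planar graphs.
We are given an undirected graph $\Gamma=(V,E)$ with $n$ vertices, edge costs $c$ and vertex weights $w$.
For $S\subseteq V$, let $c(S)$ be the total cost of the edges that leave $S$.
The {\it minimum quotient cut problem} and the {\it sparsest cut problem} ask for a set $S$ that minimizes, respectively,
\[
\frac{c(S)}{\min\{w(S),w(V\setminus S)\}}\qquad\text{and}\qquad \frac{c(S)}{w(S)\,w(V\setminus S)} .
\]
Edge expansion and conductance are special cases of the first problem. We write $W$ for the total weight and $U$ for the total cost.

In general graphs both problems are NP-hard. Leighton and Rao~\cite{LR99} approximate them within $O(\log n)$, and Arora, Rao and Vazirani~\cite{ARV09} within $O(\sqrt{\log n})$. The variant with arbitrary demands between pairs of vertices is a different problem, which we do not consider; see~\cite{CGKL21} for its planar case.

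The study of sparse cuts in planar graphs goes back to Rao~\cite{Rao87,Rao92}, who approximated the minimum quotient within $3.5$ in $\tilde O(n^2)$ time and within $O(\log n)$ in $\tilde O(n)$ time. Park and Phillips~\cite{PP93} showed that the problem is weakly NP-hard and solved it exactly in $\tilde O(n^2W)$ time. These bounds stood until the work of Abboud, Cohen-Addad and Klein~\cite{ACK20}. They solved both problems exactly in $O(n^{3/2}W\log(UW))$ time, which is $\tilde O(n^{5/2})$ for unit weights. They also proved that a truly subquadratic exact algorithm, even for unit weights, would give one for $(\min,+)$-convolution. Finally, they gave a constant factor approximation in $n\log^{O(1)}(nUW)$ time. This leaves open whether a near-linear time algorithm has to lose a constant factor. As far as we know, no truly subquadratic approximation scheme was known. We show that there is one that runs in linear time.

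\begin{theorem}\label{thm:main}
Let $\Gamma$ be an $n$-vertex planar graph whose costs and weights are integers bounded by $n^{O(1)}$, and let $0<\eps\le 1/2$. A cut whose quotient (or sparsity) is at most $1+\eps$ times the minimum can be found deterministically in $O(n\eps^{-4}\log^{O(1)}(1/\eps))$ time. Moreover, there is an absolute constant $\gamma>0$ such that for $\eps\ge(\log n)^{-\gamma}$ the time is $O(n)$.
\end{theorem}

Our starting point is the $O(n\log\log n)$ time minimum cut algorithm of Łącki and Sankowski~\cite{LS11}, which builds on~\cite{CFN04,FR06,INSW11}. It divides the graph into pieces of polylogarithmic size and summarizes each piece once by its dense distance graph. It then runs a recursion along shortest path separators in which the logarithmic factors are paid only by the boundary vertices of the pieces. We follow this plan, but we need a different summary. A sparse cut is dual to a cycle that may take long detours in order to enclose more weight, so distances do not determine it. We therefore allow a walk to be replaced by one that encloses a different weight, and we charge for the difference at the rate of the best cut that the algorithm ever finds. Under this rule a few walks between two vertices stand for all of them. If many were needed, two of them would bound a better cut.

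Several other ingredients are borrowed. Enclosed weight is made additive along walks as in~\cite{PP93}. Labels based on portals on shortest path separators are due to Thorup~\cite{Tho04} and Klein~\cite{Kle02}, and Abboud {\it et al.}~\cite{ACK20} already start from a vertex that is only close to the optimal cycle. We compute the labels one length scale at a time, as is done for hopsets by Cohen~\cite{Coh00}; Bernstein~\cite{Ber12} used shortcuts of this kind for paths with two criteria. We narrow the range of lengths by contraction, as Klein and Sairam~\cite{KS92} do. Repeated $r$-divisions followed by table lookup were used for approximate distances by Chang, Krauthgamer and Tan~\cite{CKT22}.

Section~\ref{sec:prelim} collects the known tools, and Section~\ref{sec:pp} recalls the reduction of Park and Phillips. Section~\ref{sec:near} gives a first approximation scheme that runs in near-linear time. It is the main building block of the linear time algorithm in Section~\ref{sec:linear}. Two technical arguments are deferred to the appendix.

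\section{Preliminaries}\label{sec:prelim}
Graphs other than $\Gamma$ may have loops and parallel edges. A loop and a pair of parallel edges count as simple cycles. A \emph{dart} is an edge with one of its two orientations. Every node of a rooted tree is its own ancestor. Logarithms are to base $2$.

\paragraph{Simplifying Assumptions}
We work on a word RAM with $\Theta(\log n)$-bit words. Costs are positive, weights are nonnegative, and at least two vertices have positive weight. We assume that $\Gamma$ is connected. Otherwise either the optimum is $0$, or all the weight is in one component and the other components can be dropped. We also assume that $1/\eps$ is an integer bounded by $n^{O(1)}$, since a small enough inverse polynomial $\eps$ already forces an exact answer. It suffices to achieve the ratio $e^{O(\eps)}$ and then rescale $\eps$.

\paragraph{The Objective}
For $x\in\mathbb R/\mathbb Z$ let $\|x\|$ be the distance from $x$ to $0$. Put $f(x)=\|x\|$ for the quotient and $f(x)=\|x\|(1-\|x\|)$ for the sparsity. In both cases we minimize the \emph{value} $c(S)/f(w(S)/W)$, and we denote the minimum by $\OPT$. We use only the following properties:
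\begin{equation}\label{eq:f}
f(-x)=f(x),\qquad \|x\|/2\le f(x)\le\|x\|,\qquad f(x+y)\le f(x)+f(y).
\end{equation}
To see the last one, take $x,y\in[0,1]$. If $x+y\le1$, it holds because $f$ is concave on $[0,1]$ and $f(0)=0$. Otherwise apply this case to $1-x$ and $1-y$.

\paragraph{Graph $r$-division}
A \emph{division} of a connected graph is a partition of its edges into connected subgraphs, called \emph{pieces}. A vertex that lies in more than one piece is a \emph{boundary vertex}. The \emph{boundary size} is the number of pairs $(v,P)$ such that $v$ is a boundary vertex in piece $P$. In Appendix~\ref{app:div} we derive the following from a theorem of Klein, Mozes and Sommer~\cite{KMS13}.

\begin{lemma}\label{lem:div}
Given a connected planar graph with $m$ edges and any $r$ larger than an absolute constant, one can find in $O(m)$ time a division with boundary size $O(m/\sqrt r)$ in which every piece has at most $r$ edges.
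\end{lemma}
We call such a division an \emph{$r$-division}.

\paragraph{Linear Time Subroutines}
In a planar graph we can compute in linear time an embedding~\cite{HT74}, a shortest path tree~\cite{HKRS97} and a minimum spanning tree~\cite{CT76}. A rooted tree can be preprocessed in linear time so that the $i$-th ancestor of any node is found in constant time~\cite{BF04}. If the edges of a given rooted tree are contracted one by one, the highest vertex of the contracted subtree containing a query vertex can be found in total time linear in the size of the tree and the number of queries~\cite{GT85}. Finally, the \emph{centroid decomposition} of a tree with $m$ nodes can be computed in $O(m)$ time~\cite{DPV19}. It is a rooted tree $\mathcal T$ of depth $O(\log m)$ on the same nodes, in which every connected set of nodes of the original tree has a member that is an ancestor of all its members.

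\section{Park and Phillips Reduction}\label{sec:pp}
Let $G$ be the dual of $\Gamma$, and let the \emph{length} $\ell(e)$ of an edge of $G$ be the cost of the corresponding edge of $\Gamma$. Take a rooted spanning tree of $\Gamma$ and send $w(v)/W$ units of flow along it from every vertex $v$ to the root. Modulo $1$, the net flow out of any set $S$ is $w(S)/W$. Every dart of $\Gamma$ corresponds to the dart of $G$ that crosses it from left to right. The \emph{area} $a(\cdot)\in\mathbb R/\mathbb Z$ of a dart of $G$ is the net flow along the corresponding dart of $\Gamma$, taken modulo $1$. Opposite darts have opposite areas. All of this is computed in $O(n)$ time.

The length and the area of a walk are the sums over its darts. The \emph{ratio} of a closed walk $R$ is $\ell(R)/f(a(R))$, and it is infinite if $a(R)=0$. The \emph{circulation} of $R$ assigns to each dart the number of times $R$ uses it minus the number of times $R$ uses the opposite dart. The next lemma is a form of the reduction in~\cite{PP93}.

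\begin{lemma}\label{lem:dual}
Some closed walk in $G$ has ratio at most $\OPT$. Conversely, given the circulation of a closed walk $R$ with $n^{O(1)}$ edges and finite ratio, one can find in $O(n)$ time a cut whose value is at most the ratio of $R$.
\end{lemma}
\begin{proof}
By planar duality, the integer circulations in $G$ are exactly the functions that assign $\pi(x)-\pi(y)$ to the dual of each dart $xy$, for some $\pi:V\to\mathbb Z$. If $\pi$ is the indicator of an optimal set $S$, the circulation splits into cycles of total length $c(S)$ and total area $w(S)/W$. By~\eqref{eq:f}, one of them has ratio at most $\OPT$.

For the converse, compute $\pi$ by a graph search and let $S_i=\{x:\pi(x)\ge i\}$ for $\min\pi<i\le\max\pi$. The circulation of $R$ is the sum of the circulations given by the indicators of these sets. Hence $\sum_i c(S_i)\le\ell(R)$ and $f(a(R))\le\sum_i f(w(S_i)/W)$, so one of the sets is good enough. We find it by radix sorting the vertices by $\pi$ and sweeping over them.\qed
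\end{proof}

\section{An $O(n\,\mathrm{polylog}\,n)$ Time Algorithm}\label{sec:near}
We first define the summary that takes the place of a dense distance graph. We then show how to combine the summaries of the pieces of a division. Applied to pieces that are single edges, this gives our first algorithm.

\paragraph{Links}
A \emph{link} $X$ from $u$ to $v$ consists of two vertices $u,v$ of $G$, a length $\ell(X)\ge0$ and an area $a(X)\in\mathbb R/\mathbb Z$. Every walk defines a link, which we denote by the same letter. In a concatenation $XY$ lengths and areas are added. In the reverse $X^{-1}$ the ends are swapped and the area is negated. The \emph{empty link} at $v$ goes from $v$ to $v$ and has length and area $0$. All other links that we build have positive length. Closed links and their ratios are defined as for walks.

The algorithm \emph{reports} certain closed links and remembers the one with the smallest ratio. Throughout the paper, $\rho$ denotes this smallest ratio \emph{at the end of the whole algorithm}. No link is built using $\rho$, which serves only in the analysis. We begin by reporting the boundary of a face dual to a vertex of positive weight, so $\rho$ is finite.

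Let $X$ and $Y$ be links from $u$ to $v$ and let $\eta\ge0$. We say that $X$ \emph{$\eta$-approximates} $Y$ if
\[
\ell(X)+\rho\, f(a(X)-a(Y))\le e^{\eta}\,\ell(Y).
\]

\begin{lemma}\label{lem:calc}
(a) If $X$ $\eta$-approximates $Y$ and $Y$ $\eta'$-approximates $Z$, then $X$ $(\eta+\eta')$-approximates $Z$.
(b) If $X$ and $X'$ $\eta$-approximate $Y$ and $Y'$, then $X^{-1}$ $\eta$-approximates $Y^{-1}$, and $XX'$ $\eta$-approximates $YY'$ whenever it is defined.
(c) Every reported link $Z$ satisfies $\rho f(a(Z))\le\ell(Z)$, that is, it is $0$-approximated by the empty link.
\end{lemma}
\begin{proof}
For (a), we get from~\eqref{eq:f} that
\[
\ell(X)+\rho f(a(X)-a(Z))\le e^\eta\ell(Y)+\rho f(a(Y)-a(Z))\le e^{\eta+\eta'}\ell(Z).
\]
For (b), use that $f$ is even, and add the two inequalities using~\eqref{eq:f}. Part (c) is the definition of $\rho$.\qed
\end{proof}
We use this lemma below without further mention.

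Every link $X$ that we build has a \emph{witness}, which is a walk $R$ in $G$ with the same ends such that
\begin{equation}\label{eq:witness}
\ell(R)+2\rho\, f(a(R)-a(X))\le\ell(X).
\end{equation}
A walk in $G$ is its own witness, and witnesses can be concatenated and reversed together with their links. The second term is zero everywhere except in Section~\ref{sec:terminal}, where we round areas.

\begin{lemma}\label{lem:witness}
If a closed link $X$ has ratio at most $\rho$, then so does its witness $R$.
\end{lemma}
\begin{proof}
Let $g=f(a(R)-a(X))$. Then $\ell(R)+2\rho g\le\rho f(a(X))\le\rho f(a(R))+\rho g$, so $\ell(R)+\rho g\le\rho f(a(R))$. If $a(R)=0$, this gives $g=0$ and $a(X)=0$, which is impossible. Hence the ratio of $R$ is at most $\rho$.\qed
\end{proof}

\paragraph{Labels}
Let $H$ be a connected planar graph whose vertices are vertices of $G$ and whose edges are links, where an edge traversed backwards is the reverse link. The graph $G$ is an example. A \emph{labeling of $H$ with error $\eta$} gives every vertex $v$ a set $\Lambda(v)$ of links from $v$ to vertices of $H$, including the empty link, so that:
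\begin{itemize}
\item[(L1)] every walk in $H$ from $u$ to $v$ is $\eta$-approximated by $XY^{-1}$ for some $X\in\Lambda(u)$ and $Y\in\Lambda(v)$ that end at the same vertex;
\item[(L2)] every closed walk in $H$ is $\eta$-approximated by the empty link.
\end{itemize}
Labels need not be stored. The labeling has \emph{access time} $\tau$ if any label can be produced in time $\tau$, and so has at most $\tau$ links.

It is enough to verify (L1) for simple paths and (L2) for simple cycles. Indeed, the darts of a walk can be partitioned into a simple path with the same ends, simple cycles, and pairs of opposite darts. The inequalities for the parts add up by~\eqref{eq:f}.

If $G$ has a labeling with error $\eta$, then (L2) and Lemma~\ref{lem:dual} give $\rho\le e^\eta\,\OPT$. By Lemmas~\ref{lem:witness} and~\ref{lem:dual}, the best reported link then yields a cut of value at most $e^\eta\,\OPT$. Appendix~\ref{app:cut} shows how to compute the required circulation within our time bounds. So our goal is to construct a labeling of $G$.

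We call $H$ \emph{$L$-bounded} if, in some unit, its edge lengths are positive integers with sum at most $2^L$. In the rest of this section $H$ is $L$-bounded and has $m$ edges, lengths are measured in this unit, and $L\ge\max\{2,\log(1/\eps)\}$ is an integer. Note that $m\le 2^L$. We put $\delta=\eps/(40L)$.

\subsection{Dividing Step}
We now describe the recursion along shortest path separators. The subproblems are represented implicitly, because listing them would take more than linear time. A \emph{cluster} is a set $C$ of vertices with a \emph{center} $z_C\in C$. A walk is \emph{inside} $C$ if all its vertices are in $C$.

\begin{lemma}\label{lem:cover}
In $O(m)$ time one can build a representation of a family of clusters with the following properties.
\begin{itemize}
\item[(i)] Each vertex is in at most $\kappa=O(L^2/\delta)$ clusters. Their names and centers can be listed in $O(\kappa L)$ time.
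\item[(ii)] For every walk $R$ with $0<\ell(R)\le2^L$ there is a cluster $C$ such that $R$ is inside $C$, and some vertex of $R$ is joined to $z_C$ by a path inside $C$ of length at most $\delta\ell(R)$.
\end{itemize}
\end{lemma}
\begin{proof}
If $H$ has at most two vertices, take the set $V(H)$ once with each center. Otherwise compute a shortest path tree $T$, and let $d(v)$ be the distance from its root to $v$. Remove loops and parallel edges, keeping the edges of $T$, and triangulate the graph. The edges outside $T$ form a spanning tree $T^*$ of the dual, whose nodes are the triangles. Let $\mathcal T$ be the centroid decomposition of $T^*$.

Let $\Phi(v)$ be the set of triangles that have a corner in the subtree of $T$ rooted at $v$. This set is connected in $T^*$, as in the tree decomposition of Eppstein~\cite{Epp99}. Indeed, a curve that goes closely around the subtree visits exactly these triangles and crosses no edge of $T$. Let $\tp(v)$ be the member of $\Phi(v)$ that is highest in $\mathcal T$. One bottom-up pass over $T$ computes all these values. When $v$ moves up in $T$, the set $\Phi(v)$ grows, so $\tp(v)$ can only move up in $\mathcal T$.

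A cluster is named by a triangle $\Delta$, a corner $y$ of $\Delta$, and integers $0\le i\le L$ and $j\ge0$. With $\sigma=\delta2^{i-1}$, it is the set
\[
C=\{v:\ \Delta\text{ is an ancestor of }\tp(v)\text{ in }\mathcal T,\ \ |d(v)-j\sigma|\le2^{i+1}\}.
\]
Its center is the highest ancestor $z$ of $y$ in $T$ with $\tp(z)=\Delta$ and $d(z)\ge j\sigma$. We discard the name if there is no such $z$ or if $z\notin C$. Since $\Delta\in\Phi(y)$, the ancestors of $y$ that satisfy these two conditions form a path starting at $y$. So binary search finds the center in $O(L)$ time. For a given $v$ there are $O(L)$ choices of $\Delta$ and $y$, then $L+1$ choices of $i$ and $O(1/\delta)$ choices of $j$. This proves~(i).

For (ii), adjacent vertices share a triangle, so the union of the sets $\Phi(v)$ over the vertices of $R$ is connected in $T^*$. Let $\Delta$ be its highest member in $\mathcal T$. Then $\Delta$ is an ancestor of $\tp(v)$ for every $v$ on $R$, and $\Delta=\tp(x)$ for some $x$ on $R$. Let $y$ be a corner of $\Delta$ in the subtree of $x$. Choose $i$ with $2^{i-1}<\ell(R)\le2^i$, and let $j=\lfloor d(x)/\sigma\rfloor$. The vertex $x$ satisfies both conditions for the center, so the center is an ancestor of $x$. The tree path between them is inside $C$ and is shorter than $\sigma\le\delta\ell(R)$. Finally, $|d(v)-d(x)|\le\ell(R)\le 2^i$ for every $v$ on $R$, so $R$ is inside $C$.\qed
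\end{proof}

\subsection{Reducing Step}
The next procedure keeps the number of links between two vertices small. We refer to it as \emph{reducing} a list.

\begin{lemma}\label{lem:reduce}
Given a list of links from $u$ to $v$, one can report some closed links and select $t=O(\delta^{-1}\log\delta^{-1})$ links of the list, so that every link of the list is $\delta$-approximated by a selected one. This takes $O(\log\delta^{-1})$ time per link.
\end{lemma}
\begin{proof}
Select a shortest link $X_0$, and report $XX_0^{-1}$ for every $X$ in the list. Then
\begin{equation}\label{eq:spread}
\rho f(a(X)-a(X_0))\le\ell(X)+\ell(X_0).
\end{equation}
If $\ell(X)\ge2\ell(X_0)/\delta$, then~\eqref{eq:spread} shows that $X_0$ $\delta$-approximates $X$. Split the remaining links into $O(\log\delta^{-1})$ groups according to $\lfloor\log(\ell(X)/\ell(X_0))\rfloor$.

Fix a group, and let $A$ be the maximum of $\|a(X)-a(X_0)\|$ over it. Lengths within the group differ by a factor of at most $2$. So~\eqref{eq:f} and~\eqref{eq:spread} give $\rho A\le6\ell(X)$ for every $X$ in the group. The areas of the group lie in an arc of length $2A$. Cut it into $O(1/\delta)$ arcs of length at most $\delta A/6$, and select a shortest link of the group in each of them. If $X'$ is selected in the arc of $X$, then
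\[
\ell(X')+\rho f(a(X')-a(X))\le\ell(X)+\rho\delta A/6\le(1+\delta)\ell(X).
\]
We keep the nonempty groups and arcs in search trees.\qed
\end{proof}

\subsection{Conquering Step}
We can now combine labelings. Apart from the construction in Lemma~\ref{lem:cover}, all the work is charged to boundary vertices.

\begin{lemma}\label{lem:merge}
Suppose that $H$ has a division with boundary size $b$, and that every piece $P$ has a labeling $\Lambda_P$ with error $\eta$ and access time $\tau$. Then in time
\[
O(m)+b\,(\tau+\eps^{-2})\,\eps^{-2}L^{O(1)}
\]
one can construct a labeling of $H$ with error $\eta+\eps$ and access time $\tau\eps^{-2}L^{O(1)}$. Every new link arises from links in the labels of the pieces by reversals and by binary concatenations nested to depth $O(L)$.
\end{lemma}
\begin{proof}
Let $B$ be the set of boundary vertices. Call a cluster \emph{active} if it meets $B$. We find the active clusters and the sets $B\cap C$ by listing the clusters of each vertex of $B$.

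\smallskip\noindent\emph{The tables.}
For every active $C$ and $0\le i\le L+1$ we compute tables $D^i_C(x)$ of at most $t$ links from $z_C$ to $x$. Only nonempty tables are stored. The table $D^0_C(z_C)$ holds the empty link, and the other tables $D^0_C(x)$ are empty. In round $i=0,\dots,L$ we form, for each active $C$, the set $K^i_C$ of the following links and their reverses:
\begin{itemize}
\item the links of $\Lambda_P(v)$, for all $v\in(B\cap C)\cup\{z_C\}$ and all pieces $P$ containing $v$;
\item the links of $D^i_{C'}(v)$, for all $v\in B\cap C$ and all clusters $C'$ containing $v$.
\end{itemize}
We then start from the empty link at $z_C$ and perform $17$ Bellman--Ford steps in $K^i_C$. In one step, every current link that ends at a vertex $x$ is extended by every link of $K^i_C$ that starts at $x$. After that, the list of old and new links ending at each vertex is reduced. The final lists are the tables $D^{i+1}_C(x)$. By induction on the steps, every concatenation of at most $17$ links of $K^i_C$ from $z_C$ to $x$ is $17\delta$-approximated by a link of $D^{i+1}_C(x)$.

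Write $D_C$ for $D^{L+1}_C$. After the last round we report $X^{-1}Y$ for all $v\in B$, all $C$ containing $v$, and all $X,Y\in D_C(v)$.

\smallskip\noindent\emph{The labels.}
The label of $v\in B$ consists of the empty link and the reverses of the links of $D_C(v)$, for all $C$ containing $v$. A vertex $v\notin B$ lies in a single piece $P$. Its label consists of $\Lambda_P(v)$ and all links $YX^{-1}$ such that $Y\in\Lambda_P(v)$ ends at some vertex $x$, the cluster $C$ is active and contains $v$, and $X\in D_C(x)$. Labels are produced only on request.

\smallskip\noindent\emph{Accuracy of the tables.}
Let $\eta_i=\eta+19\delta i$. We prove the following statements, in which $C$ is any active cluster. The first two hold for $i\le L+1$ and the third for $i\le L$.
\begin{description}
\item[$(1_i)$] Every walk inside $C$ from $z_C$ to a vertex $v\in B$, of length less than $2^i$, is $\eta_i$-approximated by a link of $D^i_C(v)$.
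\item[$(2_i)$] Every walk $R$ between $u,v\in B$ with $0<\ell(R)\le2^{i-1}$ is $(\eta_i+2\delta)$-approximated by $X^{-1}Y$, where $X\in D^i_{C'}(u)$ and $Y\in D^i_{C'}(v)$ for some cluster $C'$ containing $u$ and $v$.
\item[$(3_i)$] Every walk inside $C$ from $z_C$ to a vertex of $B$, of length less than $2^{i+1}$, is $(\eta_i+2\delta)$-approximated by a concatenation of at most $16$ links of $K^i_C$.
\end{description}
Statement $(1_0)$ holds because a walk of length less than $1$ has no edges.

Assume $(1_i)$ and let $R$ be as in $(2_i)$. Lemma~\ref{lem:cover} gives a cluster $C'$, which is active, and a short path from $R$ to $z_{C'}$. Insert this path and its reverse into $R$. The area does not change and the length grows by at most $2\delta\ell(R)$, so the new walk $2\delta$-approximates $R$. It splits at $z_{C'}$ into two walks inside $C'$, each of length at most $(1+\delta)\ell(R)<2^i$. Applying $(1_i)$ to both proves $(2_i)$.

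Assume $(2_i)$ and take a walk as in $(3_i)$. Its visits to $B$ cut it into \emph{segments}. Each segment lies in one piece and has both ends in $(B\cap C)\cup\{z_C\}$. Group the visits by $\lfloor\lambda/2^{i-1}\rfloor$, where $\lambda$ is the length walked before the visit. There are at most four groups. The subwalk between the first and the last visit of a group is shorter than $2^{i-1}$, so it is empty or, by $(2_i)$, it is approximated by two links of $K^i_C$. The rest of the walk consists of at most four segments, one before each group. By (L1), each of them is $\eta$-approximated by two links of $K^i_C$. This proves $(3_i)$. The Bellman--Ford steps add an error of $17\delta$, so $(3_i)$ implies $(1_{i+1})$.

\smallskip\noindent\emph{Accuracy of the labels.}
We claim that if $C$ is active, then every walk inside $C$ from $z_C$ to any vertex $v$, of length less than $2^{L+1}$, is $\eta_{L+1}$-approximated by the reverse of a link in the label of $v$. For $v\in B$ this is $(1_{L+1})$. Otherwise let $P$ be the piece of $v$. Split the walk at its last visit to $B$, or at its start if there is no such visit, and call this vertex $u$. The second part lies in $P$, so it is $\eta$-approximated by $Y_uY_v^{-1}$, where $Y_u\in\Lambda_P(u)$ and $Y_v\in\Lambda_P(v)$ end at some vertex $x$. The first part is empty or is covered by $(3_L)$. Since $Y_u\in K^L_C$, the whole walk is $(\eta_L+2\delta)$-approximated by at most $17$ links of $K^L_C$ followed by $Y_v^{-1}$. Hence it is $\eta_{L+1}$-approximated by $XY_v^{-1}$ for some $X\in D_C(x)$, as claimed.

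Now let $R$ be a simple path or a simple cycle with at least one edge, so $\ell(R)\le2^L$. If $R$ avoids $B$, it lies in one piece and is handled by the labeling of that piece. If $R$ is a path that meets $B$, the cluster given by Lemma~\ref{lem:cover} is active. We insert the detour to its center and apply the claim to both halves, which gives (L1). If $R$ is a cycle that meets $B$, we start it at a vertex of $B$. By $(2_{L+1})$ it is approximated by a reported link, which gives (L2). In both cases the error is at most $\eta_{L+1}+2\delta\le\eta+40L\delta=\eta+\eps$.

\smallskip\noindent\emph{Running time.}
There are at most $b\kappa$ active clusters, and each pair $(v,P)$ with $v\in B$ is used by at most $\kappa$ of them. So in every round $\sum_C|K^i_C|=O(b\kappa(\tau+\kappa t))$. A Bellman--Ford step handles $O(t|K^i_C|)$ links. Each link costs $O(L)$ time, for reducing and for finding its table in a search tree. There are $L+1$ rounds, and at most $b\kappa t^2$ links are reported at the end. A label is produced in $O(\tau\kappa tL)$ time. The bounds follow, since $\kappa$ and $t$ are at most $\eps^{-1}L^{O(1)}$. Every round increases the depth of concatenations by at most $17$.\qed
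\end{proof}

A piece that is a single edge has a labeling with error $0$. Each endpoint gets the empty link and the edge, and we report the edge if it is a loop. The division into single edges has boundary size at most $2m$, so we obtain the following.

\begin{corollary}\label{cor:basic}
A labeling of $H$ with error $\eps$ and access time $\eps^{-2}L^{O(1)}$ can be constructed in $m\eps^{-4}L^{O(1)}$ time. Every link that is built is a walk in $H$ with $2^{O(L)}$ edges.
\end{corollary}

For $H=G$ this is an approximation scheme that runs in $n\eps^{-4}\log^{O(1)}n$ time. It does not need the bound on the input numbers. With unit-cost arithmetic, and with comparison sorting in Lemma~\ref{lem:dual}, it takes $n\eps^{-4}\log^{O(1)}(U/\eps)$ time for arbitrary integer costs and weights.

\section{An $O(n)$ Time Algorithm}\label{sec:linear}
Let $\mu=\lceil\log n\rceil/\eps$ and $r=\mu^{k}$, where $k$ is a large constant that we fix at the end. None of the exponents written as $O(1)$ in the time bounds below depends on $k$. We compute an $r$-division of $G$, construct a labeling of every piece, and combine these labelings by Lemma~\ref{lem:merge}. The last step is cheap, because the boundary size is only $O(n/\sqrt r)$. Two obstacles remain. The lengths within one piece may still span $\Theta(\log n)$ scales, and even without this Corollary~\ref{cor:basic} would spend $\log^{O(1)}r$ time per edge. We remove them in turn.

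\subsection{Scaling Step}
Let $L'=\lceil10\log r\rceil$. We replace each piece by $L'$-bounded graphs, which we call its \emph{windows}.

\begin{lemma}\label{lem:windows}
In $O(n)$ total time one can construct the windows of all pieces. Each window is a connected $L'$-bounded planar graph with at most $r$ edges, and all windows together have $O(n)$ edges. If every window has a labeling with error $\eta$ and access time $\tau$, then every piece has a labeling with error $\eta+\eps$ and access time $O(\tau\log n)$.
\end{lemma}
\begin{proof}
Fix a piece $P$ and a rooted minimum spanning tree $F$ of $P$. Let $\psi(v)$ be the area of the path in $F$ from the root to $v$. For a dart $e$ from $u$ to $v$ put
\begin{equation}\label{eq:hat}
\hat a(e)=\psi(u)+a(e)-\psi(v).
\end{equation}
This is zero on $F$, and otherwise it is the area of the fundamental cycle of $e$. That cycle has at most $r$ edges, and none is longer than $e$. So it is a witness of a closed link with length $r\ell(e)$ and area $\hat a(e)$, which we report. Thus every dart satisfies
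\begin{equation}\label{eq:short}
\rho f(\hat a(e))\le r\ell(e).
\end{equation}

Let $q=r^4$, and for $j\ge0$ let $\theta_j=q^{j-1}$. The edges of $P$ shorter than $\theta_j$ have the same connected components as the edges of $F$ shorter than $\theta_j$. Let $\rep_j(v)$ be the vertex highest in $F$ in the component of $v$. Let $S_j(v)$ be the link from $v$ to $\rep_j(v)$ with length $r\theta_j$ and area $\psi(\rep_j(v))-\psi(v)$. The path in $F$ is its witness.

For every edge $e=uv$ of $P$ with $\theta_j\le\ell(e)<q^2\theta_j$, the graph $H_j$ has the edge $S_j(u)^{-1}\,e\,S_j(v)$, with its length rounded up to a multiple of $\theta_j$. The vertices of $H_j$ are the ends of these edges. The windows of $P$ are the connected components of the graphs $H_j$. They are minors of $P$, so they are planar. In the unit $\theta_j$, the total length of a window is at most $r(q^2+2r)\le r^{10}$. Every edge of $P$ appears in at most two windows.

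The label of $v$ in $P$ consists of the empty link and all links $S_j(v)X$, where $\rep_j(v)$ is a vertex of $H_j$ and $X$ is in its label there. Only $O(\log n)$ values of $j$ occur.

Let $R$ be a simple path or a simple cycle in $P$ from $u$ to $v$, with at least one edge. Choose $j$ so that its longest edge has length in $[q\theta_j,q^2\theta_j)$. The edges of $R$ of length at least $\theta_j$ form a walk $R_j$ in one window. Let $R'=S_j(u)\,R_j\,S_j(v)^{-1}$. Then
\[
\ell(R')\le\ell(R)+r(2r+1)\theta_j+2r\theta_j .
\]
The values of $\psi$ cancel in $a(R)-a(R')$, and what remains is the sum of $\hat a(e)$ over the darts of $R$ shorter than $\theta_j$. By~\eqref{eq:short}, $\rho f(a(R)-a(R'))\le r^2\theta_j$. The total loss is at most $6r^2\theta_j\le\eps q\theta_j\le\eps\ell(R)$, so $R'$ $\eps$-approximates $R$. If $R$ is a path, (L1) for $R_j$ now gives (L1) for $R$. If $R$ is a cycle, then $R_j$ is closed, has the same area as $R'$ and is not longer. So (L2) for $R_j$ gives (L2) for $R$.

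For the construction, we bucket sort the edges of all pieces together by $\lfloor\log_q\ell(e)\rfloor$. In each piece we go in increasing order through the values of $j$ at which some edge is used or contracted. We contract the edges of $F$ and find the vertices $\rep_j(\cdot)$ with the structure of~\cite{GT85}. Whenever a vertex $x$ stops being a representative, we store the current $j$ and $\rep_j(x)$ at $x$. Following these pointers from $v$ gives $\rep_j(v)$ for all $j$ in $O(\log n)$ time. Every vertex also keeps the sorted list of its windows.\qed
\end{proof}

\subsection{Terminal Step}\label{sec:terminal}
If $\eps$ is not too small, we divide the windows once more. After rounding, the new pieces come in so few types that each type needs to be solved only once.

\begin{lemma}\label{lem:table}
There is an absolute constant $\gamma>0$ such that for $\eps\ge(\log n)^{-\gamma}$ one can construct labelings of all windows, with error $4\eps$ and access time $(L'/\eps)^{O(1)}$, in $O(n)$ total time.
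\end{lemma}
\begin{proof}
Let $s=(L'/\eps)^{k'}$ for a large absolute constant $k'$, and let $\gamma=1/(3k')$. Then $\log r=O(\log\log n)$ and $s=O(\sqrt{\log n})$. Compute an $s$-division of every window. Let $Q$ be one of its pieces, let $\theta$ be the unit of the window, and put $M=r^{10}$.

We first round the areas. Take any rooted spanning tree of $Q$, and define $\psi$ and $\hat a$ for this tree as in~\eqref{eq:hat}. Let $A$ be the maximum of $\|\hat a(e)\|$ over the darts of $Q$. Suppose that $A>0$. We report a fundamental cycle that attains the maximum, which gives $\rho A\le2M\theta$. Let $p$ be the least integer with $2^{-p}\le\eps A/(4M)$. The areas in a window are multiples of $1/W$, so $p=O(\log n)$. Fix one dart $e$ of every edge, view $\hat a(e)$ as a number in $[-A,A]$, and round it towards zero to $h(e)2^{-p}$ with $h(e)$ an integer. Then $|h(e)|\le8M/\eps$. If $A=0$, we put $p=0$ and $h(e)=0$.

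Let $Q'$ be obtained from $Q$ by replacing each such dart $e$ from $u$ to $v$ with the link $e'$ of length $(1+\eps)\ell(e)$ and area $h(e)2^{-p}+\psi(v)-\psi(u)$. By the choice of $p$,
\[
2\rho f(a(e')-a(e))\le\eps\theta\le\eps\ell(e).
\]
Hence the witness of $e$ satisfies~\eqref{eq:witness} for $e'$, and $e'$ $2\eps$-approximates $e$. So a labeling of $Q'$ with error $\eps$ is a labeling of $Q$ with error $3\eps$.

The \emph{type} of $Q$ is the same graph with its vertices numbered from $1$, with lengths $\ell(e)/\theta$ and with areas $h(e)2^{-p}$. It is described by $O(s\log r+\log\log n)=o(\log n)$ bits, which we compute in time linear in the size of $Q$. We use this description as an index into an array with $n^{o(1)}$ entries. When a type is met for the first time, we run the algorithm of Corollary~\ref{cor:basic} on it. We store all its labels and the best closed link reported in this run, if there is one. All these runs take $n^{o(1)}$ time together.

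A stored link from $u$ to $v$ is translated to $Q'$ by multiplying its length by $(1+\eps)\theta$ and adding $\psi(v)-\psi(u)$ to its area. This maps every walk in the type to the same walk in $Q'$, and it preserves the difference between the areas of two links with the same ends. For each $Q$ we report the translation of the stored closed link. As a result, every link reported in the run on the type has ratio at least $\rho/((1+\eps)\theta)$. The proof of Corollary~\ref{cor:basic} uses nothing about $\rho$ except Lemma~\ref{lem:calc}(c), so it applies to the type with this number in place of $\rho$. Therefore the translated labels form a labeling of $Q'$ with error $\eps$ and access time $(L'/\eps)^{O(1)}$.

Finally, we apply Lemma~\ref{lem:merge} to each window, which gives error $4\eps$. For a window with $m$ edges this takes $O(m)+(m/\sqrt s)(L'/\eps)^{O(1)}$ time. The exponent does not depend on $k'$, so the time is $O(m)$ if $k'$ is large enough.\qed
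\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The algorithm consists of the following steps:
\begin{enumerate}
\item Build $G$ with its lengths and areas, an $r$-division of $G$, and the windows of all pieces. This takes $O(n)$ time.
\item Construct labelings of the windows. If $\eps\ge(\log n)^{-\gamma}$, use Lemma~\ref{lem:table}, which takes $O(n)$ time. Otherwise use Corollary~\ref{cor:basic}. In this case $\log r=O(\log(1/\eps))$, so the time is $O(n\eps^{-4}\log^{O(1)}(1/\eps))$.
\item By Lemma~\ref{lem:windows}, every piece now has a labeling with error at most $5\eps$ and access time $O(\mu^{O(1)})$. Apply Lemma~\ref{lem:merge} to $G$, with $L=O(\log n)$. This takes $O(n+(n/\sqrt r)\mu^{O(1)})$ time, which is $O(n)$ if $k$ is large enough.
\item Turn the best reported link into a cut of value at most $\rho$, as described in Appendix~\ref{app:cut}.
\end{enumerate}
The labeling of $G$ has error at most $6\eps$, so $\rho\le e^{6\eps}\,\OPT$. All lengths are multiples of $\eps/q$ bounded by $n^{O(1)}$, and all areas have a common denominator $W\cdot2^{O(\log n)}$. Thus every number fits in a constant number of words. This completes the proof.

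\appendix

\section{Proof of Lemma~\ref{lem:div}}\label{app:div}
Klein, Mozes and Sommer~\cite{KMS13} prove the following. Given a biconnected triangulated plane graph with $N$ vertices and any $r$ larger than a constant, one can cover its edges in $O(N)$ time by $O(N/r)$ subgraphs, called regions. Each region has at most $r$ vertices, and $O(\sqrt r)$ of them are shared with other regions.

If $m\le r$, we use a single piece. Otherwise we subdivide every edge into three, triangulate the resulting simple graph, and apply this theorem. Each original edge is assigned to one region that contains its middle part. A region receives at most $r$ edges, since every such edge contributes two vertices of its own.

Suppose that a vertex $v$ is incident to an edge assigned to a region $Z$ and to an edge assigned to another region. Let $x$ and $x'$ be subdivision vertices next to $v$ on these two edges. The path $x,v,x'$ starts in $Z$ and ends in another region, so it contains a vertex that $Z$ shares with another region. That vertex determines $v$. Hence there are $O(\sqrt r)$ such vertices $v$ for each region, and $O(m/\sqrt r)$ such pairs $(v,Z)$ in total. The pieces are the connected components of the edge sets assigned to the regions. Components of one set have no common vertices, so the boundary size is the number of these pairs.

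\section{Recovering the Cut}\label{app:cut}
By Lemmas~\ref{lem:dual} and~\ref{lem:witness}, it suffices to compute the circulation of the witness of some closed link with ratio at most $\rho$. Whenever we build a link, including when we produce a label, we store pointers to the links that it was made from. Concatenations are nested to total depth $O(\log n)$, so every witness has $n^{O(1)}$ edges.

\subsection{Without the Array of Types}
We give the best reported link multiplicity $1$ and scan all links in reverse order of creation. Each link passes its multiplicity on to the links that it was made from, with a separate counter for each direction. In the end the multiplicities are on darts of $G$ and on paths in the trees $F$ of Lemma~\ref{lem:windows}. For such a path we add its multiplicity at one end and subtract it at the other. The net use of an edge of $F$ is then the sum of these numbers in the subtree below it. The time is $O(n)$ plus a constant for every link that was built.

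\subsection{With the Array of Types}
When Lemma~\ref{lem:table} is used, we cannot afford to scan the run on a type again for every piece of that type. We first make the multiplicities small, and then pack them into words.

Suppose that the best link was reported in Step~3 of the algorithm. We maintain a closed sequence of links with ratio at most $\rho$, which at first consists of this link alone. In one iteration we replace every concatenation made by the application of Lemma~\ref{lem:merge} to $G$ with its two parts. We then use a stack to split the sequence into closed sequences without repeated vertices, and we keep one with the smallest ratio. By~\eqref{eq:f}, the ratio does not increase. After $O(\log n)$ iterations only links from the labels of the pieces and their reverses remain. A sequence without repeated vertices uses each link at most twice. So every iteration takes $O((n/\sqrt r)\mu^{O(1)})$ time, and the total is $O(n)$ if $k$ is large enough. The final sequence has at most $r+1$ links from the labels of any one piece, since these links have both ends in that piece. If the best link was reported before Step~3, we keep it as it is.

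We now pass multiplicities on as before, but stop at the translated links. Each link of the sequence expands into $2^{O(L')}=r^{O(1)}$ translated links, and each of those is a walk with $r^{O(1)}$ edges. Hence every dart of a window is used $r^{O(1)}$ times.

With every link stored for a type we also store how many times it uses each dart of the type. This vector has at most $2s$ fields. We give each field $O(\log r)$ bits, enough for the totals above, so the vector fits in one word. For every piece $Q$ of an $s$-division we add up the vectors of its translated links, multiplied by their multiplicities. This takes constant time per link. Unpacking the sum takes time linear in the size of $Q$ and gives the multiplicities of its darts. From there we pass them on to the darts of $G$ and to the paths in the trees $F$, as before. The total time is $O(n)$.

\end{document}
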